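\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\title{Compact higher genus surfaces without conjugate points and with zero Liouville entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct, on every compact orientable surface of genus greater than one, a Riemannian metric without conjugate points whose geodesic flow has zero entropy for the Liouville measure. The metric is of class $C^{2,\alpha}$ for some $\alpha>0$, and of class $C^\infty$ outside a single point. Thus the conjecture of Freire and Ma\~n\'e, that such a metric must be flat, fails in a regularity class where Pesin theory applies. The geodesic flow is expansive, and yet its Green bundles coincide almost everywhere.
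\end{abstract}

\section{Introduction}

A compact surface without conjugate points of genus greater than one looks hyperbolic from the topological point of view. By Morse \cite{morse}, its geodesics stay at bounded distance from those of a hyperbolic metric. Climenhaga, Knieper and War \cite{ckw} proved that the geodesic flow has a unique measure of maximal entropy, which has full support and is Bernoulli. Mamani and Ruggiero \cite{mr} proved that the expansive points, whose geodesics lie in no strip, are dense in the unit tangent bundle. These results do not tell whether a geodesic chosen at random, with respect to the Liouville measure, has a non-zero Lyapunov exponent.

In 1982 Freire and Ma\~n\'e \cite{fm} conjectured that a compact manifold without conjugate points has positive Liouville entropy unless it is flat; see \cite{gg} for a recent account. This is true without focal points, by the work of Pesin \cite{pesin}. For surfaces of curvature $K\leq0$, Osserman and Sarnak \cite{os} bounded the entropy from below by the mean of $\sqrt{-K}$. Rodriguez Hertz, Rodriguez Hertz and Wu \cite{rrw} recently proved that the Liouville measure of such a surface is ergodic when the genus is greater than one and the metric is $C^{3,1}$. Knieper \cite{knieper} proved the conjecture for surfaces with continuous Green bundles, a class studied further in \cite{gr,wu}. However, Ballmann, Brin and Burns \cite{bbb} showed that Green bundles may be discontinuous, and the conjecture has remained open even for surfaces.

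Our main result is a counterexample which is smooth at every point but one.

\begin{teo}\label{main}
Let $M$ be a compact connected orientable surface of genus greater than one, and let $g_0$ be a $C^\infty$ metric of nonpositive curvature on $M$ containing a flat cylinder. There is $\alpha>0$ such that every $C^{2,\alpha}$ neighborhood of $g_0$ contains a metric $g$, conformal to $g_0$, with the following properties.
\begin{enumerate}
\item It has no conjugate points, it is $C^\infty$ outside one point, and it is a $C^{2,\alpha}$ limit of $C^\infty$ metrics with Anosov geodesic flow.
\item At Liouville almost every point all Lyapunov exponents vanish and the two Green bundles coincide. The Liouville entropy is zero.
\item Every point of $T_1M$ is an expansive point, and the geodesic flow is expansive.
\end{enumerate}
\end{teo}

Every such $M$ carries a metric $g_0$: insert a flat cylinder along a simple closed geodesic of a hyperbolic metric, and smooth the warping function keeping it convex. The geodesic flow of $g$ is of class $C^{1,\alpha}$. Our exponent $\alpha$ is small, and we do not decide the conjecture for metrics which are $C^\infty$ everywhere. The theorem does have consequences for such metrics. For instance, the Liouville entropy of smooth Anosov metrics has no positive lower bound in terms of curvature bounds, diameter and injectivity radius. In the negatively curved examples with small entropy of Erchenko and Katok \cite{ek}, by contrast, the geometry degenerates.

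We now outline the proof. Ma\~n\'e and Bochi \cite{bochi} destroy Lyapunov exponents by sending the unstable direction to the stable one; see \cite{bv} for a version for H\"older cocycles. Here this idea meets two obstacles. First, if the unstable direction overtakes the stable one along a single geodesic, conjugate points appear. Second, a perturbation of a metric cannot be localized in $T_1M$. We close the gap between the two directions gradually, adding oscillations of increasing frequency in the manner of Nash \cite{nash}. At each scale we abandon the orbits which return too soon, as is done for quasi-periodic cocycles in \cite{young,wy}. An orbit with gap $W$ must not return before it has expanded by about $1/W$. This condition can be read at a scale close to $W$, and at that scale a conformal factor of $C^2$ size close to $W^{1/2}$ is able to close the gap.

Section 2 states the inductive step. Section 3 builds the conformal factors. Sections 4 and 5 show that the perturbation does little harm outside a small flow box, and that most orbits take a long time to come back to this box. The gap is closed in Section 6, and items 1 and 2 of Theorem \ref{main} are proved in Section 7. Section 8 contains some consequences, and Section 9 deals with expansivity.

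\section{Preliminaries}

\subsection{Green bundles and Liouville entropy}

We identify the unit tangent bundles of all metrics by rescaling vectors, and measure norms with fixed smooth metrics on $M$ and $T_1M$. Given a metric $g$, we write $K$ for its curvature, $\phi_t$ for its geodesic flow, $X$ for the generator, $\mu$ for the Liouville probability measure and $h(g)$ for the entropy of $\mu$. The transverse plane $T_v(T_1M)/\mathbb RX$ is the space of initial data $(J,J')$ of normal Jacobi fields.

If $g$ has no conjugate points, the unstable and stable Green bundles are spanned by $(1,u^+)$ and $(1,u^-)$. The functions $u^\pm$ solve $Xu+u^2+K=0$, are bounded in terms of $\min K$, and satisfy $u^+(-v)=-u^-(v)$. Put $w=u^+-u^-\geq0$. Then
\begin{equation}\label{xw}
Xw=-(u^++u^-)w.
\end{equation}

\begin{teo}[\cite{kling,eber,fm}]\label{known}
Let $g$ be a $C^\infty$ metric on $M$. Its geodesic flow is Anosov if and only if $g$ has no conjugate points and $w>0$ everywhere. In this case the Green bundles are the Anosov bundles, distinct geodesics of the universal covering are never bi-asymptotic, and $h(g)=\int u^+d\mu=\frac12\int w\,d\mu$.
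\end{teo}

If $w>0$, then \eqref{xw} shows that in the frame $(1,u^\pm)/\sqrt w$ the transverse part of $D\phi_t$ is
\begin{equation}\label{frame}
\diag(e^{s},e^{-s}),\qquad s=\frac12\int_0^tw\circ\phi_{t'}\,dt'.
\end{equation}
We call it the Green frame. We also use that the weak bundles of a smooth Anosov flow in dimension three are $C^1$ when the flow preserves volume, or when all its expansion and contraction rates are close to $1$. This is the $C^1$ section theorem \cite{hps}, which also gives $C^1$ dependence on a parameter.

\subsection{Admissible metrics}

Fix $g_0$ as in Theorem \ref{main}. All metrics will lie in a fixed small $C^2$ neighborhood of $g_0$. A $C^\infty$ metric $g$ is \emph{$L$-admissible at $x\in M$} if
\begin{enumerate}
\item[(i)] it has no conjugate points, $w\geq1/L$, and $\|g\|_{C^5}\leq L^5$;
\item[(ii)] it is flat on the disc $\mc D$ of center $x$ and radius $r=L^{-1/100}$;
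\item[(iii)] $w(v)\leq L^{-9/10}$ for some unit vector $v$ at $x$.
\end{enumerate}

Constants are chosen in the following order. The letter $C$ denotes positive constants which depend only on $g_0$ and may change from line to line, also in expressions like $L^C$. Next we fix a number $A$, large compared with all these exponents, and put
\[ \delta=L^{-A}. \]
Finally $L$ is large in terms of $A$, and $o(1)$ refers to $L\to\infty$. Thus each explicit positive power of $\delta$ below absorbs a factor $L^C$, and $\log(1/\delta)=o(L)$.

Theorem \ref{main} will follow by iterating the next statement.

\begin{pro}\label{step}
There are $\alpha,c>0$ with the following property. Let $g$ be $L$-admissible at $x$, with $L$ large. Then there is a smooth function $U$ supported in $\mc D$ such that $g'=e^{2U}g$ is $L'$-admissible at some point, with $L'\geq e^{L^2}$ and with disc $\mc D'\subset\mc D$, and
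\begin{enumerate}
\item $\|U\|_{C^{2,\alpha}}\leq L^{-1/10}$ and $\|U\|_{C^1}\leq\delta$;
\item $h(g')\leq(1-c)h(g)$;
\item $\frac1L\int\log\|D\phi'_L\|\,d\mu'\leq2h(g)+L^{-1/2}$, where $\phi'_t$ and $\mu'$ refer to $g'$.
\end{enumerate}
\end{pro}

Until this proposition is proved, $g$ denotes an $L$-admissible metric.

\subsection{Synchronized flows}

\begin{lem}\label{lip}
The functions $u^\pm$ are $L^C$-Lipschitz. So is the inverse of the exponential map at any point of the universal covering.
\end{lem}

\begin{proof}
Differentiating the Riccati equation gives
\[ du^-=\int_0^\infty\exp\Big(2\int_0^tu^-\circ\phi_{t'}\,dt'\Big)\,\phi_t^*dK\,dt. \]
By \eqref{frame} the exponential is at most $CLe^{-2s}$ and $\|D\phi_t\|\leq CLe^s$, where $s\geq t/(2L)$. This bounds $du^-$, and $du^+$ by symmetry. Again by \eqref{frame}, the Jacobi field with data $(0,1)$ at $v$ equals $2\sinh(s)/\sqrt{w(v)w(\phi_tv)}$, which is at least $t/(CL)$.
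\end{proof}

Following Parry \cite{parry}, we shall measure time by the amount of expansion. Put $\varepsilon=L^{-1/3}$. A smooth vector field $Z$ on $T_1M$, with flow $\psi_t$, is \emph{synchronized} if $\|Z\|_{C^1}\leq L^C$, $|Z|\geq L^{-C}$, the flow is Anosov, the projections of the Anosov splitting have norm at most $L^C$, and for $t\geq0$
\begin{equation}\label{rates}
L^{-C}e^{(1-\varepsilon)t}\leq\|D\psi_t|_{E^u}\|,\ \|D\psi_{-t}|_{E^s}\|\leq L^Ce^{(1+\varepsilon)t}.
\end{equation}
Then $\|D\psi_t\|\leq L^Ce^{1.01|t|}$. If $\psi'_t$ is the flow of another field $Z'$, differentiation of $\psi_{t-s}\circ\psi'_s$ with respect to $s$ gives
\begin{equation}\label{drift}
d(\psi_tv,\psi'_tv')\leq L^Ce^{1.01|t|}\big(d(v,v')+\|Z-Z'\|_{C^0}\big),
\end{equation}
also in the universal covering.

\begin{lem}\label{crit}
Let $\|Z\|_{C^1}\leq L^C$ and $|Z|\geq L^{-C}$. Suppose that the planes $T(T_1M)/\mathbb RZ$ have a continuous frame, bounded together with its inverse by $L^C$, in which $D\psi_t$ acts as $\diag(e^t,e^{-t})+O(L^{-1/2})$ for $0\leq t\leq1$. Then $Z$ is synchronized.
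\end{lem}

\begin{proof}
The cone criterion gives two invariant line fields in the quotient planes. They are $O(L^{-1/2})$-close to the axes of the frame, and their rates are $\pm1+O(L^{-1/2})$. The component of $D\psi_t\xi$ along $Z$ changes by the integral of the transverse component against a coefficient of size $L^C$. Hence the two line fields lift to invariant line fields $E^u,E^s$, the corrections along $Z$ being convergent integrals of size $L^C$.
\end{proof}

By Lemma \ref{lip} there is a smooth function $\rho$ with $\rho(-v)=\rho(v)$, $|\rho-w/2|\leq L^{-2}$ and $\|\rho\|_{C^4}\leq L^C$. By \eqref{frame} and Lemma \ref{crit}, the field $Z_0=X/\rho$ is synchronized.

\section{Oscillating perturbations of the Euclidean plane}\label{sscreen}

In this section we construct a conformal factor which acts in a prescribed way on a small set of lines, and much more weakly on all other lines.

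Put $v_\theta=(\cos\theta,\sin\theta)$ and $n_\theta=(-\sin\theta,\cos\theta)$. The unit vector $v_\theta$ at the point $sn_\theta+tv_\theta$ has coordinates $(t,s,\theta)$. Thus $X=\partial_t$, the pair $z=(s,\theta)$ is an oriented line, and the Liouville volume is $dt\,dz$, where $dz=ds\,d\theta$. The components of a tangent vector at $z$ are the Jacobi data $(J,J')$ at $t=0$. Reversal of lines is $\iota(s,\theta)=(-s,\theta+\pi)$. Define
\[ B(\kappa)=\{|s|\leq\kappa,\ |\sin\theta|\leq\kappa\},\qquad \omega(z)=\frac{\delta}{\delta+|s|+|\sin\theta|}, \]
and let $B^+(\kappa)$ be the component of $B(\kappa)$ containing $(0,0)$.

If $U$ is supported in the unit disc and is $C^1$ small, a geodesic of $e^{2U}|dx|^2$ which arrives along a line $z$ leaves along a line $S(z)$. The \emph{scattering map} $S$ preserves $dz$ and satisfies $\iota S\iota=S^{-1}$.

Given $0<W\leq L^{-9/10}$, put
\begin{gather*}
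\tau=L^{-1/25},\qquad \ell=\delta W^{3/2},\qquad k=\delta^{-1}W^{-1.56},\\
\Lambda=k\ell=W^{-0.06},\qquad \zeta=1/\log(1/W).
\end{gather*}
Note that $\delta\geq W^{2A}$ and $\Lambda\tau\geq W^{-0.01}$. We write $a\lesssim b$ if $a\leq\zeta^{-p}b$ for large $L$, where $p$ depends only on $A$ and on the orders of the derivatives and decay rates involved. A \emph{cell} is a square of the grid $\ell\mathbb Z^2$ contained in $[-\delta,\delta]^2$. The cells form at most $2W^{-3/2}$ rows, the $j$-th of which has $\theta$ in an interval $I_j$ of length $\ell$. Fix a smooth $2\pi$-periodic function $\beta\geq-1$ of mean zero, equal to $-1$ outside one interval of length $\zeta$ in each period, with $|\beta^{(m)}|\leq C_m\zeta^{-m-1}$.

\begin{pro}\label{screen}
Let $a_j$ be smooth real functions, supported in the $j$-th row, with $|D^ma_j|\leq C_mW(\zeta\ell)^{-m}$ for all $m\geq0$. There are phases $\varphi_j$ and a smooth function $U$ supported in $[-\tau,\tau]\times[-3\delta,3\delta]$, with scattering map $S$, such that:
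\begin{enumerate}
\item $|D^mU|\leq W^{0.18}k^{m-2}$ for $m\leq300$.
\item Along every geodesic, $z$ varies by $\lesssim W/k$. On $B^+(20\delta)$,
\[ DS=\begin{pmatrix}1&0\\q&1\end{pmatrix}+O(W^{1.055}),\qquad q(s,\theta)=\sum_ja_j(s,\theta)\beta(ks+\varphi_j). \]
\item There is an area preserving diffeomorphism $\bar S$, equal to $S$ outside $B(7\delta)$, with $\iota\bar S\iota=\bar S^{-1}$ and
\[ |D^m(\bar S-\id)|\leq W^{1.74}k^{m-1}\omega\qquad(0\leq m\leq3). \]
\end{enumerate}
\end{pro}

\begin{proof}
We invert the Radon transform row by row \cite{natterer}, and add the rows with random phases, as in \cite{sz}.

\emph{Step 1: one row.} Call a function negligible if each of its Schwartz seminorms is $O(W^p)$ for every $p$. Let $\Psi$ be the periodic function of mean zero with $\Psi''=\beta$. Let $\Pi$ be a Fourier multiplier in $s$ whose symbol is a fixed smooth even function of $\xi/k$, equal to $0$ for $|\xi|\leq k/4$ and to $1$ for $|\xi|\geq k/2$. Put
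\[ H_j=k^{-2}\,\Pi\big[a_j\Psi(ks+\varphi_j)\big],\qquad H=\sum_jH_j. \]
For $n\neq0$, the Fourier transform of $a_je^{inks}$ on $|\xi|\leq k/2$ is $O((|n|\zeta\Lambda)^{-p})$ for every $p$. So omitting $\Pi$ changes $H$ by a negligible function, and
\begin{equation}\label{hess}
|\partial_s^2H-q|+|\partial_s\partial_\theta H|+|\partial_\theta^2H|\lesssim W/\Lambda=W^{1.06}.
\end{equation}
Let $|D_s|$ be the multiplier with symbol $|\xi|$, and define
\[ \Phi_j=\frac1{2\pi}|D_s|H_j,\qquad V_j(x)=\int_{I_j}\Phi_j(x\cdot n_\theta,\theta)\,d\theta. \]
By the Fourier slice theorem, the integral of $V_j$ over the line $(s,\theta)$, $|\theta|\leq\pi/2$, is $H_j(s,\theta)$. Since $\Phi_j$ has no frequencies below $k/4$, we have
\begin{equation}\label{phi}
|\partial_s^m\partial_\theta^n\Phi_j|\lesssim Wk^{m-1}\ell^{-n}\big(1+k(|s|-\delta)_+\big)^{-p}
\end{equation}
for all $n,p\geq0$ and all integers $m$, where negative powers of $\partial_s$ are Fourier multipliers. As $\partial_\theta(x\cdot n_\theta)=-x\cdot v_\theta$, each integration by parts in the definition of $V_j$ gains a factor $\lesssim1/(\Lambda|x\cdot v_\theta|)$. Fix $\theta_j\in I_j$. For $|x|\leq2$ the function $x\cdot v_\theta$ varies by at most $2\ell\ll1/\Lambda$ on $I_j$, and we obtain
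\begin{equation}\label{packet}
|D^mV_j(x)|\lesssim W\Lambda k^{m-2}\big(1+\Lambda|x\cdot v_{\theta_j}|\big)^{-p}.
\end{equation}
Outside $[-\tau/2,\tau/2]\times[-2\delta,2\delta]$, either $|x\cdot v_\theta|\geq|x|/2\geq\tau/4$ on $I_j$, or $|x\cdot n_\theta|\geq\max(1.8\delta,(|x|-\tau)/2)$ on $I_j$. By integration by parts in the first case and by \eqref{phi} in the second, $V_j$ is negligible there.

Let $\gamma\subset\{|x|\leq2\}$ be a segment of direction $\theta$, and let $d_j=\min_{\theta'\in I_j}|\sin(\theta-\theta')|$. Then
\begin{equation}\label{segment}
\Big|\int_\gamma D^mV_j\Big|\lesssim Wk^{m-2}\frac{\ell}{\ell+d_j}.
\end{equation}
For $d_j\leq\ell$ this follows from \eqref{packet}. For $d_j>\ell$, integrate each wave $\partial_s^m\Phi_j(x\cdot n_{\theta'},\theta')$ explicitly along $\gamma$ and use \eqref{phi}.

\emph{Step 2: the phases.} Choose the $\varphi_j$ independently and uniformly. Then the $V_j$ are independent and have mean zero. By Hoeffding's inequality, a sum of bounded independent centered variables exceeds $\log(1/W)$ times the $\ell^2$ norm of their bounds with probability at most $2\exp(-\frac12\log^2(1/W))$.

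The $\ell^2$ norm of the bounds in \eqref{packet} is $\lesssim W^{0.19}k^{m-2}$. For \eqref{segment} it is $\lesssim Wk^{m-2}$, and it is $\lesssim W^{7/4}k^{m-2}\delta/|\sin\theta|$ if $|\sin\theta|\geq2\delta$. Fix an integer $m_0\geq2000(A+1)$. For derivatives of order at most $m_0$, it suffices to control a net of points and segments whose cardinality is a power of $1/W$, because the next derivatives are bounded by such powers. So one choice of phases works for all points and segments.

Let $U$ be $\sum V_j$ times a cutoff which equals $1$ on $[-\tau/2,\tau/2]\times[-2\delta,2\delta]$ and is supported in $[-\tau,\tau]\times[-3\delta,3\delta]$. The cutoff makes a negligible change. A line outside $B(4\delta)$ which meets the support has $|\sin\theta|>4\delta$ and $|s|\leq|\sin\theta|$. Therefore
\begin{equation}\label{ubound}
|D^mU|\lesssim W^{0.19}k^{m-2}\quad(m\leq m_0),\qquad\Big|\int_\gamma D^mU\Big|\lesssim\eta(z)k^{m-2}\quad(m=1,2)
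\end{equation}
for every segment $\gamma$ of a line $z$, where $\eta=W$ on $B(4\delta)$ and $\eta=W^{7/4}\omega$ outside. This proves item 1.

\emph{Step 3: geodesics.} In Euclidean arc length the geodesic equation is $\dot x=v_\theta$, $\dot\theta=\nabla U\cdot n_\theta$. In the coordinates $(t,s,\theta)$ this is the field $\partial_t+\mc P$, where
\[ \mc P=(\nabla U\cdot n_\theta)\,(s,-t,1),\qquad|D\mc P|\leq W^{0.18},\qquad|D^2\mc P|\leq W^{0.18}k. \]
We follow the orbit of $(-1,z)$ for time $2$. By \eqref{ubound} and integration by parts against powers of $t$, the partial integrals of $\mc P$ and $D\mc P$ along the line $z$ are $\lesssim\eta/k$ and $\lesssim\eta$. By Gronwall's inequality, the orbit stays within $\lesssim\eta/k$ of the unperturbed one.

Let $\mc B(t)$ be the integral of $D\mc P$ along the orbit up to time $t$. It differs from the integral along the line by $\lesssim\eta W^{0.18}$. The fundamental matrix $Y$ of the variational equation satisfies $Y=I+\mc BY-\int\mc B\,D\mc P\,Y$, so $|Y-I-\mc B|\lesssim\eta W^{0.18}$. Finally, the integral of the last two components of $\mc P$ over the whole line is $(-\partial_\theta H,\partial_sH)$ up to a negligible term, for $|\theta|\leq\pi/2$. With \eqref{hess} this proves item 2.

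\emph{Step 4: the map $\bar S$.} We know that $|S-\id|\lesssim\eta/k$. The higher variational equations give $|D^mS|\leq C_mk^{m-1}$ for $1\leq m<m_0$. Interpolating on balls of radius $1/k$ we get, outside $B(5\delta)$ and for $m\leq3$,
\[ |D^m(S-\id)|\lesssim\eta^{1-3/(m_0-1)}k^{m-1}\leq W^{1.745}\omega k^{m-1}, \]
since $\eta\geq W^{2A+2}$. On $B^+(8\delta)$ the map $S(s,\theta)=(s',\theta')$ is $C^1$ close to the identity. So it has a generating function $\mc H(s,\theta')$, with $\theta'-\theta=\partial_s\mc H$ and $s'-s=-\partial_{\theta'}\mc H$. Normalize $\mc H$ to vanish at a point of the annulus $B^+(6.5\delta)\setminus B^+(5.5\delta)$. On this annulus $|\mc H|\lesssim\delta W^{1.745}/k$ and $|D^{m+1}\mc H|\lesssim W^{1.745}k^{m-1}$ for $m\leq3$.

Multiply $\mc H$ by a cutoff equal to $0$ inside the annulus and to $1$ outside it. Since $1/\delta\leq k$, the last bounds persist, and the product generates the required map on $B^+(7\delta)$. On the other component we define $\bar S$ as $\iota\bar S^{-1}\iota$.
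\end{proof}

We call $U$ a \emph{screen} with parameter $W$.

\section{Auxiliary Anosov flows}\label{saux}

We now place a sequence of screens in the flat disc $\mc D$. Our aim is to show that the flow keeps its hyperbolicity, with uniform bounds, if each scattering map $S$ is replaced by $\bar S$. Put $t_*=\frac1{10}\log(1/\delta)$.

\begin{lem}\label{center}
There is a unit vector $v_0$ at $x$, with $w(v_0)\leq2L^{-9/10}$, whose $Z_0$-orbit, lifted from a lift $\tilde x$ of $x$, stays at distance more than $\delta^{1/2}$ from all other lifts of $x$ for $|t|\leq t_*+2$.
\end{lem}

\begin{proof}
Consider the directions within $\delta^{1/4}$ of the vector in (iii). They satisfy the bound on $w$ by Lemma \ref{lip}. By \eqref{drift} their orbits stay within distance $1$ of a single geodesic segment, of length at most $L^C$. So at most $L^C$ lifts of $x$ matter. By Lemma \ref{lip}, each of them excludes a set of directions of measure at most $L^C\delta^{1/2}$.
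\end{proof}

Take Euclidean coordinates on $\mc D$ with origin $x$ and with $v_0=(1,0)$. Put
\[ W_0=w(v_0)/2\in[1/(2L),L^{-9/10}],\qquad W_{n+1}=W_n^{21/20}, \]
and let $\ell_n,k_n,\zeta_n$ be the corresponding parameters. For $n\leq\log^2L$ let $\mc D_n$ be the disc of radius $4\tau$ around $x_n=(10n\tau,0)$. These discs are disjoint and lie within $o(r)$ of $x$. The coordinates of a line with respect to $x_n$ are $(s+|x_n|\sin\theta,\theta)$. This change preserves $dz$, and changes $\omega$ by a bounded factor.

Let $U_n$ be a screen with parameter $W_n$, translated to $x_n$, with maps $S_n$ and $\bar S_n$. Its amplitudes will be chosen in Section \ref{sgap}; until then they are arbitrary. In the coordinates centered at $x_n$, on the box $|t|\leq\tau$, $|s|\leq3\tau$, consider the diffeomorphism
\[ (t,z)\mapsto\big(t,\ z+\chi(t/\tau)(\bar S_nz-z)\big), \]
where $\chi$ increases from $0$ near $-1$ to $1$ near $1$. It sends $\partial_t$ to a field $X+P_n$. Here $P_n$ is supported in the box, and orbits crossing $\mc D_n$ are scattered by $\bar S_n$. By Proposition \ref{screen},
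\begin{equation}\label{pn}
|D^mP_n|\leq L^CW_n^{1.74}k_n^{m-1}\omega\qquad(m\leq3).
\end{equation}
The image of $dt\,dz$ is an invariant volume, equal to $dt\,dz$ near the boundary of the box because $\bar S_n$ preserves area. We define
\[ Z_n=(X+P_0+\dots+P_{n-1})/\rho. \]
This field preserves a smooth measure $\nu$, which is $\rho$ times the Liouville volume outside the discs $\mc D_i$, and $(1+o(1))\rho$ times this volume over them. The density of $\nu$ is $\delta^{-C}$-Lipschitz and lies between $L^{-C}$ and $C$, and $\nu(T_1M)\geq h(g)/C$. Let $\Omega$ be equal to $\omega$ over the discs $\mc D_i$ and to $0$ elsewhere. Since $1.74>1.1\times1.56$, \eqref{pn} gives
\begin{equation}\label{zn}
\begin{gathered}
\|Z_n-Z_0\|_{C^0}\leq L^C\delta,\qquad\|Z_n\|_{C^1}\leq L^C,\\
|D^2Z_n|\leq L^C(1+\Omega/\delta),\qquad\|Z_n\|_{C^{2,1/10}}\leq\delta^{-C}.
\end{gathered}
\end{equation}

Consider the flow box $\mc F=\{|t|\leq r/4,\ |s|\leq r/4\}$. An orbit \emph{visits} $B(\kappa)$ when it enters $\mc F$ through $\{-r/4\}\times B(\kappa)$. An orbit of $Z_n$ crosses $\mc F$ in time $o(1)$, and meanwhile $z$ changes by $o(\delta)$. Outside the discs $\mc D_i$ the reverse of an orbit is an orbit. Their times agree up to a factor $1+o(1)$, since $\rho$ is even and $L^C$-Lipschitz.

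Let $\mc F^-$ and $\mc F^+$ be the parts of $\mc F$ where $t\leq-r/8$ and $t\geq r/8$. Write $E^{cs},E^{cu}$ for the weak bundles.

\begin{pro}\label{aux}
\begin{enumerate}
\item Two visits of an orbit of $Z_n$ to $B(\delta^{4/5})$ are separated by a time greater than $t_*+1$.
\item $Z_n$ is synchronized.
\item Each weak bundle $E$ satisfies $\|DE\|_{L^2}\leq L^C$ and $\|E\|_{C^{1,1/10}}\leq\delta^{-C}$.
\item For $z\in B(\delta^{9/10})$, the bundle $E^{cu}$ on $\mc F^-$ and the bundle $E^{cs}$ on $\mc F^+$ are spanned by $\partial_t$ and by vectors $e_n^+(z)=(1,u_n^+(z))$ and $e_n^-(z)=(1,u_n^-(z))$ respectively, with
\[ |u_n^\pm|\leq C,\qquad|Du_n^\pm|\leq\delta^{-0.92},\qquad|u_{n+1}^\pm-u_n^\pm|\leq W_n^{1.7}. \]
\end{enumerate}
\end{pro}

\begin{proof}
We prove items 1 and 2 for all the fields $Z=Z_n+\sigma(Z_{n+1}-Z_n)$, $0\leq\sigma\leq1$. They also satisfy \eqref{zn}.

An orbit visiting $B(\delta^{4/5})$ passes within $C\delta^{4/5}$ of $\pm v_0$. By \eqref{drift} it then stays within $L^C\delta^{0.69}$ of the $Z_0$-orbit of $\pm v_0$ for time $t_*+2$. A second visit within time $t_*+1$ would bring the lifted geodesic of $\pm v_0$ back within $\delta^{1/2}$ of a lift of $x$. This lift is not $\tilde x$, because lifted geodesics minimize length, and Lemma \ref{center} excludes the others. This proves item 1.

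For item 2, identify the transverse plane in the $i$-th box with the tangent plane of the slice where its coordinate $t$ is constant. In the coordinates $z$, the derivative of a full or partial crossing of this box is $I+O(W_i^{1.74}\omega)$. The Green frame of $g$ has condition number at most $CL$ and is $L^C$-Lipschitz. So in this frame a passage through $\mc F$ modifies \eqref{frame} by a factor $I+O(L^{-1/2}\omega+L^C\delta)$. In unit time there are at most $L^C$ passages. At most one of them visits $B(\delta^{4/5})$, and the others have $\omega\leq2\delta^{1/5}$. Hence Lemma \ref{crit} applies.

For the remaining items we treat $E^{cs}$, the other bundle being symmetric. Now identify the transverse plane with the contact plane of $g$, and use its horizontal and vertical frame. The angle $\vartheta$ of an invariant line satisfies an equation $Z\vartheta=\mc R(v,\vartheta)$. Here $\mc R$ is a trigonometric polynomial in $\vartheta$, whose coefficients are smooth functions of $v,Z,DZ$ with first and second derivatives at most $L^C$. Along $E^{cs}$, by item 2,
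\[ \Pi_t:=\exp\Big(-\int_0^t\partial_\vartheta\mc R\circ\psi_{t'}\,dt'\Big)\leq L^Ce^{-1.98t}. \]
We differentiate the equation in $v$ and in $\sigma$, and solve along orbits:
\begin{align*}
d\vartheta&=-\int_0^\infty\Pi_t\ \psi_t^*(\partial_v\mc R)\,dt,\\
\partial_\sigma\vartheta&=-\int_0^\infty\Pi_t\,\big(\partial_\sigma\mc R-d\vartheta(\partial_\sigma Z)\big)\circ\psi_t\,dt.
\end{align*}
Put $\Omega^*=\int_0^\infty e^{-0.9t}\,\Omega\circ\psi_t\,dt$. The first formula and \eqref{zn} give $|d\vartheta|\leq L^C(1+\Omega^*/\delta)\leq L^C/\delta$. The second formula and \eqref{pn} then give $|\partial_\sigma\vartheta|\leq L^CW_n^{1.74}\Omega^*$.

At the points of $\mc F^+$ considered in item 4, item 1 yields $\Omega^*\leq C(\delta^{1/5}+e^{-0.9t_*})\leq C\delta^{0.09}$. Since $u_0^\pm(z)=u^\pm(0,z)$ is bounded, item 4 follows.

For $\sigma=0$, the invariance of $\nu$ gives $\|\Omega^*/\delta\|_{L^2}\leq L^C\|\Omega/\delta\|_{L^2}$. Also $\|\Omega/\delta\|_{L^2}^2\leq C\log(1/\delta)$, which proves the first bound in item 3. For the second, the variational equations give $\|D^2\psi_t\|\leq\delta^{-C}e^{2.02t}$ and $|D\Pi_t|\leq\delta^{-C}e^{-0.97t}$. Moreover $\partial_v\mc R(v,\vartheta(v))$ has $C^{1/10}$ norm at most $\delta^{-C}$. By interpolation, the integrand in the formula for $d\vartheta$ has $C^{1/10}$ norm at most $\delta^{-C}e^{-0.8t}$.
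\end{proof}

\section{Return times to a small box}\label{sreturn}

By Kac's formula, the mean time between visits to a box of size $\delta$ is of order $h(g)/\delta^2$. Here we show that few orbits return much sooner. It is essential that the leading constant does not depend on $L$.

\begin{pro}\label{return}
Let $T\leq\delta^{-3}$. The set of $z\in B(20\delta)$ such that the $Z_n$-orbit of $(-r/4,z)$ makes another visit to $B(20\delta)$ within time $T$, in the past or in the future, has area at most
\[ C\delta^2\big(T\delta^2/h(g)+\delta^{1/100}\big). \]
\end{pro}

Let $\psi_t$ be the flow of $Z=Z_n$, and write $f_t=f\circ\psi_t$. In this section the divergence, the product $\langle\cdot,\cdot\rangle$, the norm $\|\cdot\|_2$ and the mean value $\bar f$ refer to $\nu$. A function is \emph{tame} if its $C^{1/10}$ norm is at most $\delta^{-C}$. Put $R=\delta^{-1/25}$.

\begin{lem}\label{decay}
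Let $Y$ be a $C^1$ vector field tangent to $E^{cs}$, and let $0\leq t'\leq t''\leq\delta^{-4}$. Then $\big|\int_{t'}^{t''}\langle\dv Y,f_t\rangle\,dt\big|$ is at most
\begin{align}
&L^C\|Y\|_2\big(e^{-0.9t'}\|Df\|_2+\|f\|_2\big)&&\text{if $f$ is $C^1$},\label{d1}\\
&L^C\big(\|Y\|_2+\|\dv Y\|_2\big)\big(\|f\|_2+\delta^2\big)&&\text{if $f$ is tame}.\label{d2}
\end{align}
The same holds for $E^{cu}$, with $f_{-t}$ in place of $f_t$.
\end{lem}

\begin{proof}
Write $Y=Y^s+\kappa Z$, with $Y^s\in E^s$ and $|Y^s|+|\kappa|\leq L^C|Y|$. Then $\langle\dv Y,f_t\rangle=-\int(Y^sf_t+\kappa\,\partial_tf_t)\,d\nu$. The first term decays by \eqref{rates}, and the second can be integrated in $t$. This gives \eqref{d1}.

A tame function is within $\delta^6$ of a function with $C^1$ norm at most $\delta^{-C}$. For the latter use the Cauchy--Schwarz inequality when $t\leq L$, and \eqref{d1} when $t\geq L$. This gives \eqref{d2}.
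\end{proof}

\begin{lem}\label{variance}
Let $f$ be tame, with $|f|\leq L^C/R$, and supported in $\mc F$ over a set of lines of area at most $CR\delta^2$. Then $\|f\|_2\leq L^C\delta^{1.02}$, and for $T\leq\delta^{-4}$
\[ \Big\|\int_0^T(f_t-\bar f)\,dt\Big\|_2\leq L^C\delta^{1.02}\sqrt T. \]
\end{lem}

\begin{proof}
The first bound is clear, and $|\bar f|\leq L^C\delta^2$. Let $\varpi$ be the density of $\nu$ with respect to the fixed metric of $T_1M$. Using the gradient and Laplacian of that metric, put $\xi=\nabla\Delta^{-1}(\varpi(f-\bar f))$. Elliptic estimates give $\|D\xi\|_2\leq L^C\delta^{1.02}$ and $\|\xi\|_{C^{1,1/10}}\leq\delta^{-C}$. The kernel of $\nabla\Delta^{-1}$ is $O(d^{-2})$, where $d$ is the distance. Its integral over $t$ is $O(1/|z-z'|)$, and the integral of this over a set of area $CR\delta^2$ is $O(R^{1/2}\delta)$. Hence also $\|\xi\|_\infty\leq L^C\delta^{1.02}$.

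Decompose $\xi=\xi^s+\xi^u$, with $\xi^s\in E^{cs}$ and $\xi^u\in E^{cu}\cap Z^\perp$. Then $f-\bar f=f^s+f^u$, where $f^{s}=\dv(\xi^{s}/\varpi)$ and $f^u=\dv(\xi^u/\varpi)$. These are $1/\varpi$ times the divergences of $\xi^s$ and $\xi^u$ in the fixed metric. By Proposition \ref{aux}(3) they are tame, and their $L^2$ norms are at most $L^C(\|D\xi\|_2+\|\xi\|_\infty)\leq L^C\delta^{1.02}$. By \eqref{d2},
\[ \Big\|\int_0^Tf^s_t\,dt\Big\|_2^2=2\int_0^T\!\!\int_0^{t'}\langle f^s,f^s_t\rangle\,dt\,dt'\leq L^C\delta^{2.04}\,T. \]
The same holds for $f^u$, because $\langle f^u,f^u_t\rangle=\langle f^u,f^u_{-t}\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{return}]
By Proposition \ref{aux}(1) we may assume $T\geq t_*$. Let $0\leq b_0\leq1$ be a smooth bump at scale $\delta$, equal to $1$ on $B(21\delta)$ and supported in $B(22\delta)$. Let $\chi^\pm(t)\geq0$ be bumps at scale $r$, of integral one, supported in the ranges of $t$ of $\mc F^\pm$. Put $a=\chi^+b_0/\rho$ and $b=\chi^-b_0/\rho$. On $\mc F^\pm$ we have $\nu=\rho\,dt\,dz$ and $Z=\partial_t/\rho$. So $\int_0^{T+1}\langle a,b_t\rangle\,dt$ bounds the integral over $B(20\delta)$ of the number of later visits within time $T$. Since return maps preserve area, the integral of the number of earlier visits is the same.

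We first spread $a$ along the stable direction. We work near $B^+(22\delta)$; the other component is treated likewise. Let $e$ be the constant vector $e_n^-(0)$, let $\chi_1$ be a fixed cutoff equal to $1$ near $0$, and put
\[ F(z)=\chi_1\Big(\frac s{R\delta}\Big)\int_{-\infty}^0b_0(z+\lambda e)\,d\lambda,\qquad Y=\frac{\chi^+(t)}\rho F(z)\,e_n^-(z). \]
Then $|F|\leq C\delta$, $|DF|\leq C$ and $eF=b_0+O(1/R)$. The support of $F$ lies in $B(CR\delta)$ and has area at most $CR\delta^2$. By Proposition \ref{aux}(4), the divergence of $Fe_n^-$ with respect to $dz$ is
\[ eF+(u_n^--u_n^-(0))\,\partial_\theta F+F\,\partial_\theta u_n^-=b_0+O(1/R). \]
Thus $a=\dv Y+a'$, where $Y$ is tangent to $E^{cs}$ and $a'$ satisfies the hypotheses of Lemma \ref{variance}. Moreover $\|Y\|_2\leq L^C\delta^{1.98}$ and $\|\dv Y\|_2\leq L^C\delta$. In the same way $b=\dv Y'+b'$, with $Y'$ tangent to $E^{cu}$. Therefore
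\[ \langle a,b_t\rangle=\langle\dv Y,b_t\rangle+\langle\dv Y',a'_{-t}\rangle+\langle a'-\bar a,\,b'_t-\bar b\rangle+\frac{(\int b_0\,dz)^2}{\nu(T_1M)}. \]

For $1\leq T'\leq4T$, integrate this identity against the tent function of height one supported on $[t_*,t_*+2T']$. The tent is an average of indicator functions of intervals. Since $\|Db\|_2\leq L^C$ and $\|b\|_2\leq L^C\delta$, the first term contributes at most $L^C\delta^{2.07}$, by \eqref{d1}. The second contributes at most $L^C\delta^{2.02}$, by \eqref{d2}. The third contributes
\[ \frac1{T'}\Big\langle\int_{-T'}^0(a'_t-\bar a)\,dt,\ \int_{t_*}^{t_*+T'}(b'_t-\bar b)\,dt\Big\rangle\leq L^C\delta^{2.04}, \]
by Lemma \ref{variance}. The last contributes at most $CT'\delta^4/h(g)$.

Now $\langle a,b_t\rangle$ is nonnegative, and it vanishes for $0\leq t\leq t_*+1/2$. The tents with $T'=1,2,4,\ldots\leq4T$ add up to at least $1/2$ on $[t_*+1/2,T+1]$. Summing over them proves the proposition.
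\end{proof}

\section{Closing the gap between the stable and unstable directions}\label{sgap}

We are ready to choose the screens. For the metric $e^{2(U_0+\dots+U_{n-1})}g$, a geodesic entering $\mc F$ at $z\in B^+(12\delta)$ leaves at
\[ \mc S_nz=S_{n-1}\circ\dots\circ S_0(z). \]
By Proposition \ref{screen}, $|\mc S_n-\id|=o(\delta)$ and $D\mc S_n=I+o(1)$. For $n\geq1$, item 1 of that proposition and the variational equations give $|D^m\mc S_n|\leq Ck_{n-1}^{m-1}$ for $1\leq m\leq202$. Define the \emph{gap}
\[ G_n(z)=\det\big(e_n^-(\mc S_nz),\ D\mc S_n(z)\,e_n^+(z)\big),\qquad z\in B^+(12\delta). \]
The \emph{half-orbits of level $n$} of $z$ are the backward $Z_n$-orbit of $(-r/4,z)$ and the forward $Z_n$-orbit of $(r/4,\mc S_nz)$. Let $\mc T(\kappa)=[-r/4,r/4]\times B(\kappa)$.

Put $t_n=\frac65\log(1/W_n)$. Let $N$ be the largest integer with $t_N\leq c_1h(g)\delta^{-2}$, where $c_1>0$ depends only on $g_0$ and is fixed below. Since $1/(2L)\leq h(g)\leq C$, we have $1\leq N\leq C\log(1/\delta)\leq\log^2L$, and
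\begin{equation}\label{depth}
\log(1/W_N)\geq\tfrac12c_1h(g)\delta^{-2}\geq L^3.
\end{equation}

\begin{pro}\label{gap}
The screens $U_0,\dots,U_{N-1}$ can be chosen so that:
\begin{enumerate}
\item $G_N\geq W_N$ on $B^+(12\delta)$, and $G_N\leq3W_N$ on a set $\Gamma_N\subset B^+(\delta)$ of area at least $\delta^2/2$.
\item If a half-orbit of level $N$ of $z\in B^+(12\delta)$ returns to $\mc T(12\delta)$ after time $t$, then $G_N(z)\geq e^{-0.88t}$.
\end{enumerate}
\end{pro}

\begin{proof}
We construct sets $\Gamma_0\supset Q_0\supset\Gamma_1\supset Q_1\supset\cdots\supset\Gamma_N$ such that
\begin{equation}\label{ind}
G_n\geq W_n\ \text{ on }B^+(12\delta),\qquad G_n\leq3W_n\ \text{ on }\Gamma_n.
\end{equation}
Take $\Gamma_0=[-\delta/2,\delta/2]^2$. Then \eqref{ind} holds for $n=0$, because $G_0(z)=w(0,z)=2W_0+O(L^C\delta)$.

\emph{The inductive step.} Suppose that $U_0,\dots,U_{n-1}$ and $\Gamma_n$ are chosen. Identify $z$ with the line $\mc S_nz$, written in the coordinates centered at $x_n$. This identification preserves area and is $C^1$ close to the identity. Through it we regard the cells of side $\ell_n$ as subsets of $B^+(12\delta)$. Keep a cell if it is contained in $\Gamma_n$ and contains a point whose two half-orbits of level $n$ do not return to $\mc T(15\delta)$ within time $t_n$. Let $Q_n$ be the union of the kept cells.

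Let $\pi_n(z)=1+o(1)$ be the product of the first components of $e_n^-(\mc S_nz)$ and $D\mc S_n(z)e_n^+(z)$, in the coordinates centered at $x_n$. For any screen $U_n$, Propositions \ref{screen}(2) and \ref{aux}(4) give
\begin{equation}\label{update}
G_{n+1}=G_n+\pi_nq+O(W_n^{1.055})=G_n+\pi_nq+o(W_{n+1}).
\end{equation}

On a kept cell, the function $(G_n-2W_{n+1})/\pi_n$ lies between $0$ and $4W_n$. We approximate it by a polynomial in the coordinates of the cell. Freezing $u_n^\pm$ changes it by $O(\delta^{-0.92}\ell_n)=O(W_n^{3/2})$. For $n=0$ the result is constant. For $n\geq1$ its derivatives of order $m\leq201$ are at most $Ck_{n-1}^m$, and
\begin{equation}\label{scales}
k_{n-1}\ell_n=W_{n-1}^{0.015}\leq W_n^{0.01}.
\end{equation}
So there is a polynomial $p$ of degree at most $200$ with $\pi_np=G_n-2W_{n+1}+O(W_n^{3/2})$ on the cell. As $|p|\leq5W_n$ there, $|D^mp|\leq CW_n\ell_n^{-m}$.

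Let $0\leq\chi\leq1$ be a cutoff at scale $\zeta_n\ell_n$, supported in the cell and equal to $1$ on the concentric square of side $(1-\zeta_n)\ell_n$. Let $a_j$ be the sum of the functions $\chi p$ over the kept cells of the $j$-th row, and let $U_n$ be the screen given by Proposition \ref{screen}. By \eqref{update}, on a kept cell
\[ G_{n+1}=G_n+\chi\,\beta(k_ns+\varphi_j)\,(G_n-2W_{n+1})+o(W_{n+1}), \]
while
\begin{equation}\label{outside}
G_{n+1}=G_n+o(W_{n+1})\qquad\text{outside }Q_n.
\end{equation}
Since $\chi\beta\geq-1$, we get $G_{n+1}\geq W_{n+1}$ everywhere, and $G_{n+1}\leq3W_{n+1}$ where $\chi\beta=-1$. In each kept cell this last set contains disjoint rectangles, with sides at least $1/k_n$, which fill a proportion $1-O(\zeta_n)$ of the cell. Let $\Gamma_{n+1}$ be their union. This completes the induction.

\emph{The area of $\Gamma_N$.} By \eqref{scales}, the cells of side $\ell_n$ contained in $\Gamma_n$ fill a proportion $1-O(W_n^{0.01})$ of it. In those which are not kept, every point has an early return. Hence Proposition \ref{return} bounds their total area. The area of $\Gamma_0\setminus\Gamma_N$ is therefore at most
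\[ C\delta^2\sum_{n<N}\big(\zeta_n+W_n^{0.01}+\delta^{1/100}+t_n\delta^2/h(g)\big)\leq(Cc_1+o(1))\,\delta^2, \]
because $t_n$ and $1/\zeta_n$ grow geometrically. We fix $c_1$ with $Cc_1\leq1/4$. This proves item 1.

\emph{Returns.} Let $z$ and $t$ be as in item 2. Proposition \ref{aux}(1) gives $t\geq t_*$. We claim that $t\geq t_n-1$ if $z\in Q_n$. We may assume $t_n\geq t_*$, that is, $W_n\leq\delta^{1/12}$. Let $z'$ be a point for which the cell of $z$ was kept. The quantities $|z-z'|$, $|\mc S_Nz-\mc S_nz'|$ and $\|Z_N-Z_n\|_{C^0}$ are at most $L^C\ell_n$. By \eqref{drift}, up to time $t_n$ the half-orbits of level $N$ of $z$ stay within
\[ L^Ce^{1.01t_n}\ell_n=L^C\delta W_n^{0.288}=o(\delta) \]
of the half-orbits of level $n$ of $z'$. If $t<t_n-1$, one of the former crosses the middle of $\mc T(13\delta)$ before time $t_n$, and so one of the latter returns to $\mc T(15\delta)$. This contradiction proves the claim.

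If $z\in Q_0$, let $n<N$ be the last index with $z\in Q_n$. By \eqref{ind} and \eqref{outside},
\[ G_N(z)\geq\tfrac12W_{n+1}=\tfrac12e^{-0.875t_n}\geq e^{-0.88t}. \]
If $z\notin Q_0$, then $G_N(z)\geq W_0/2\geq1/(4L)\geq e^{-0.88t_*}$. This proves item 2.
\end{proof}

\section{Vanishing of the Liouville entropy}

We first check that the metric just constructed is Anosov and has lost a fixed proportion of its entropy. Then we pass to the limit.

\begin{proof}[Proof of Proposition \ref{step}]
Let $U=U_0+\dots+U_{N-1}$ and $g'=e^{2U}g$. Since $k_n\leq W_n^{-2A-2}$, Proposition \ref{screen}(1) gives $\|U_n\|_{C^{2,\alpha}}\leq CW_n^{0.17}$ for $\alpha=1/(200(A+1))$. It also gives $\|U_n\|_{C^1}\leq C\delta W_n$. This proves item 1.

\emph{Visits and flights.} From now on a visit means a visit of a geodesic of $g'$ to $B(10\delta)$. Its gap $G$ is $G_N(z)$ if it enters at $z\in B^+(10\delta)$. Otherwise $G$ is the value of $G_N$ for the reversed geodesic. A \emph{flight} is a maximal piece of geodesic, possibly infinite, which remains when the passages through $\mc F$ that are visits are removed. During a flight each screen is met at a line where $S_i=\bar S_i$. So, outside the discs $\mc D_i$, the flight follows an orbit of $Z_N$ and has the same transverse derivative. Its \emph{duration} is the time $t$ of this orbit. By Propositions \ref{aux}(1) and \ref{gap}(2), and by reversibility,
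\begin{equation}\label{key}
t\geq t_*,\qquad G\geq e^{-0.9t}
\end{equation}
whenever a flight of duration $t$ is adjacent to a visit of gap $G$. In particular $e^{t/100}\geq L^C$.

Outside the interior of $\mc F$ take a transverse frame $(f^u,f^s)$ along the weak bundles of $Z_N$, with determinant $\pm1$ and with norms between $L^{-C}$ and $L^C$. A piece of flight of duration $t$ acts, up to signs, by $\diag(\lambda,1/\lambda)$, where $L^{-C}e^{(1-\varepsilon)t}\leq\lambda\leq L^Ce^{(1+\varepsilon)t}$. A visit acts by a matrix with entries at most $L^C$. By the definition of the gap, its entry $a$ from $f^u$ to $f^u$ satisfies $L^{-C}G\leq|a|\leq L^CG$.

\emph{Hyperbolicity.} Consider a vector proportional to $f^u+\sigma f^s$. Suppose that $|\sigma|\leq e^{-t}$ at the end of a flight of duration $t$. By \eqref{key}, the next visit multiplies its $f^u$ component by a factor of modulus between $|a|/2$ and $2|a|$. After this visit $|\sigma|\leq L^C/G$. If the following flight has duration $t'$, then at its end
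\[ |\sigma|\leq L^Ce^{0.9t'}e^{-1.98t'}\leq e^{-t'}. \]
So the condition reproduces itself. Intersecting the nested cones which come from the past, and taking $\sigma=0$ on a flight that is infinite in the past, we obtain along every geodesic an invariant line $\hat E^u$ which satisfies all these bounds.

A flight of duration $t$ together with the next visit multiplies the $f^u$ component by at least $L^{-C}e^{0.99t-0.9t}\geq e^{t/20}$. Since also $G\geq W_N$, the line $\hat E^u$ is uniformly exponentially expanded. Reversing time gives a uniformly contracted line $\hat E^s$, spanned by a vector $f^s+\sigma'f^u$.

Take a point of a flight, outside $\mc F$, between visits of gaps $G$ and $G'$. Let $\lambda_1,\lambda_2$ be the expansions before and after this point. Then $|\sigma|\leq L^C/(G\lambda_1^2)$ and $|\sigma'|\leq L^C/(G'\lambda_2^2)$. Both are at most $L^C/W_N$, and $|\sigma\sigma'|\leq1/2$ by \eqref{key}. The same holds on an infinite flight, where one of the two slopes is zero. So the angle between $\hat E^u$ and $\hat E^s$ is at least
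\[ \frac{L^{-C}|1-\sigma\sigma'|}{(1+|\sigma|)(1+|\sigma'|)}\geq L^{-C}W_N. \]
Hence $g'$ is Anosov, and it has no conjugate points by Theorem \ref{known}. Its function $w'$ is at least $L^{-C}W_N$ outside $\mc F$, and therefore everywhere, by \eqref{xw}.

\emph{Admissibility.} Put $L'=W_N^{-21/20}$. By \eqref{depth}, $L'\geq e^{L^2}$, $w'\geq1/L'$ and $\|g'\|_{C^5}\leq L^Ck_{N-1}^3\leq(L')^5$. Take $z\in\Gamma_N$, and let $v'=(r/4,\mc S_Nz)$, with base point $x'$. At the entrance of this visit $\hat E^u$ is within $G_N(z)$ of the direction $e_N^+$, by the bound $|\sigma|\leq e^{-t}$ and \eqref{key}. The same holds for $\hat E^s$ and $e_N^-$ at the exit. Hence $w'(v')\leq CW_N\leq(L')^{-9/10}$. The disc of radius $(L')^{-1/100}$ around $x'$ lies in $\mc D$ and misses the screens. So $g'$ is $L'$-admissible at $x'$.

\emph{Entropy.} A geodesic of $g'$ crosses $\mc F$ within $o(\delta)$ of a line. So the duration of a flight is $1+o(1)$ times the integral of $\rho$ along it. Along a geodesic of length $T$, the logarithm of the expansion of $\hat E^u$ is therefore at most
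\[ (1+o(1))\int_0^T\rho\circ\phi'_t\,dt+\sum_{\text{visits}}(\log G+C\log L), \]
plus a constant independent of $T$. We have $\int\rho\,d\mu'=(1+o(1))h(g)$. The mean number of entrances per unit length through a set of lines is its area divided by the Liouville volume of $T_1M$. Integrating, dividing by $T$ and letting $T\to\infty$, we get from Proposition \ref{gap}(1)
\[ h(g')\leq(1+o(1))h(g)-C^{-1}\delta^2\log(1/W_N)+C\delta^2\log L. \]
By \eqref{depth} and $h(g)\geq1/(2L)$, this proves item 2.

Finally, $\log\|D\phi'_L\|$ is at most $(1+o(1))\int_0^L\rho\circ\phi'_t\,dt+C(1+m)\log L$, where $m$ is the number of visits. The mean of $m$ is at most $CL\delta^2$. This proves item 3.
\end{proof}

\begin{lem}\label{start}
There are metrics conformal to $g_0$, and converging to it in the $C^\infty$ topology, which are $L$-admissible with $L\to\infty$.
\end{lem}

\begin{proof}
Let $x$ be a point of the central closed geodesic of the flat cylinder, and let $\mc D_*$ be a small closed disc around $x$. Let $Q$ be a closed disc where $K<0$. Choose a smooth function $f$ of mean zero, which vanishes on $\mc D_*$ and is positive outside $\mc D_*\cup Q$. Solve $\Delta\varphi=f$. For small $\epsilon>0$ the metric $e^{2\epsilon\varphi}g_0$ has curvature $K_\epsilon=e^{-2\epsilon\varphi}(K-\epsilon f)\leq0$. It is flat on $\mc D_*$, and $\int|K_\epsilon|\geq\epsilon/C$ on every geodesic segment of length one.

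Along a geodesic, $u=u^+\geq0$ satisfies $u'=|K_\epsilon|-u^2\geq-Cu$. Hence $u(t+1)-u(t)\geq\epsilon/C-Cu(t+1)^2$. Letting $u(t+1)$ approach $\inf u$, we get $w\geq\inf u\geq\sqrt\epsilon/C$.

On the other hand, the geodesic which is tangent at $x$ to the central curve has curvature $O(\epsilon)$ for $g_0$. So it stays in the cylinder for $|t|\leq1/(C\sqrt\epsilon)$. There $K_\epsilon\geq-C\epsilon$, and comparison for the Riccati equation gives $|u^\pm|\leq C\sqrt\epsilon$ at $t=0$. Thus the metric is $L$-admissible at $x$ with $L=C/\sqrt\epsilon$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}, items 1 and 2]
Let $g_1$ be given by Lemma \ref{start}, with $L_1$ large. Proposition \ref{step} yields $L_m$-admissible metrics $g_m$, with $L_{m+1}\geq e^{L_m^2}$ and $h(g_m)\to0$. By its first item, they stay as close to $g_0$ as we wish and converge in $C^{2,\alpha}$ to a metric $g$. The flat discs are nested and shrink to a point. Away from this point the sequence is locally eventually constant, so $g$ is $C^\infty$ there. A pair of conjugate points persists under $C^2$ small perturbations, so $g$ has none.

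The entropy is only upper semicontinuous in the metric, so we use the third item to pass to the limit. Put $L=L_m$. We have $\|g-g_{m+1}\|_{C^{2,\alpha}}\leq Ce^{-L^2/10}$. By Gronwall's inequality, the derivatives of the time $L$ maps of the two geodesic flows differ by at most $e^{CL-\alpha L^2/10}$. The ratio of the two Liouville measures tends to $1$. If $\chi^+$ is the top Lyapunov exponent of $g$, subadditivity gives
\[ 0\leq\int\chi^+d\mu\leq\frac1L\int\log\|D\phi_L\|\,d\mu\leq2h(g_m)+o(1)\longrightarrow0. \]
As the flow preserves volume, all exponents vanish almost everywhere. By Ruelle's inequality \cite{ruelle}, $h(g)=0$. Finally, $\frac12\int w\,d\mu=\int u^+d\mu$ is the mean growth rate of the unstable Jacobi fields, which is zero. Hence $w=0$ almost everywhere.
\end{proof}

\section{Some consequences}

The first consequence concerns only smooth metrics.

\begin{cor}\label{smooth}
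Let $g_0$ be as in Theorem \ref{main}. There are $C^\infty$ Anosov metrics which converge to $g_0$ in $C^{2,\alpha}$ and whose Liouville entropy tends to zero, although $h(g_0)>0$.
\end{cor}

\begin{proof}
In the proof of Theorem \ref{main} let $L_1\to\infty$, and for each $L_1$ take $g_m$ with $m$ large. The entropy of $g_0$ is positive by \cite{pesin}.
\end{proof}

So the Liouville entropy is not lower semicontinuous for the $C^{2,\alpha}$ topology on smooth metrics without conjugate points. The metrics of Corollary \ref{smooth} have bounded diameter, injectivity radius bounded from below, and curvature bounded in $C^\alpha$. Moreover, the Osserman--Sarnak inequality has no extension to Anosov surfaces of the form $h(g)\geq\int F(K)\,d\mu$, with $F$ continuous and equal to $\sqrt{-K}$ for $K\leq0$. Indeed, along our sequence the right-hand side would have a positive limit.

\begin{cor}
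In every dimension $n\geq2$ there is a compact non-flat manifold with a $C^{2,\alpha}$ metric without conjugate points and with zero Liouville entropy.
\end{cor}

\begin{proof}
Take the product of the surface of Theorem \ref{main} with a flat torus. The Jacobi equation splits, so there are no conjugate points and the exponents vanish almost everywhere.
\end{proof}

\section{Expansivity versus transversality of Green bundles}

A unit vector is an \emph{expansive point} if its lifted geodesic is bi-asymptotic to no other geodesic. Let $\mc R_0$ be the set of expansive points, and let $\mc R_1=\{w>0\}$. For smooth surfaces, the geodesic flow is Anosov exactly when $\mc R_1=T_1M$, and Mamani and Ruggiero \cite{mr} showed that it is expansive exactly when $\mc R_0=T_1M$. We finish by showing that our metric has $\mc R_0=T_1M$, although $\mc R_1$ has measure zero.

\begin{proof}[\bf Proof of Theorem \ref{main}, item 3]
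Fix $m$, and let $L$, $\delta$ and $Z_0$ refer to $g_m$. We have $g=e^{2V}g_m$ with $\|V\|_{C^1}\leq2\delta$. So the direction of a geodesic $\gamma$ of $g$, suitably parametrized, follows a vector field within $L^C\delta$ of $Z_0$.

Place transversal discs along this curve at integer times, with coordinates given by the Green frame of $g_m$. The Poincar\'e maps of $Z_0$ between consecutive discs move the centers by at most $L^C\delta$. Their derivatives at the centers are $\diag(e,1/e)+o(1)$, and their second derivatives are at most $L^C$. Thus the contraction argument of the shadowing lemma \cite[Section 18.1]{kh} applies on balls of radius $L^{-C}$. It gives a geodesic of $g_m$ within distance $L^C\delta$ of $\gamma$ in the universal covering.

Two bi-asymptotic geodesics of $g$ are shadowed in this way by bi-asymptotic geodesics of $g_m$, which coincide by Theorem \ref{known}. So their Hausdorff distance is at most $L_m^{C-A}$ for every $m$, and they coincide too. Hence $\mc R_0=T_1M$. Finally, two orbits which stay sufficiently close up to reparametrization lift to bi-asymptotic geodesics with nearby initial vectors. They therefore differ by a small time shift, and the flow is expansive.
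\end{proof}

Our exponents were not optimized. Heuristically, a gap $W$ requires cells of relative size at most $W$, and the random phases then produce a curvature of size $W^{1/2}$ at that scale. This suggests that the method cannot reach $C^\infty$ metrics, and it leads to the following statement.

\bigskip

\textbf{Conjecture:} Theorem \ref{main} holds for every $\alpha<1/2$.

\end{document}
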